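\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, bm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\ii}{{\bm i}}
\DeclareMathOperator{\diam}{diam}
\begin{document}

\title{Forced braids of point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ point vortices with positive circulations on a closed surface of positive genus, subject to an arbitrary time-periodic Hamiltonian forcing. We determine the braid types which are realized by periodic motions under every forcing: they are exactly the positive multitwists. Each of them is realized by at least $N+1$ motions, and by at least $2^N$ in the nondegenerate case. For the trivial braid we prove the homological Arnold conjecture, with the configuration space in place of a closed manifold. Nothing is assumed about the metric, the period, or the size of the forcing. The main estimate keeps periodic motions of a given braid type uniformly away from collisions.
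\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns periodic solutions of the Helmholtz--Kirchhoff equations for point vortices. Let $\Sigma$ be a closed connected oriented Riemannian surface, with complex structure ${\bm j}$ and Green's function $G$. Vortices $z_1, \ldots, z_N$ with circulations $\Gamma_1, \ldots, \Gamma_N$ move according to
\begin{align}\label{eq:vortex}
\Gamma_i \dot z_i = - {\bm j} \nabla_{z_i} H_t, \qquad H_t(z) = \sum_{i<j} \Gamma_i \Gamma_j G(z_i, z_j) + K_t(z).
\end{align}
Here $K_t$ is a smooth function on $\Sigma^N$ which depends smoothly and $T$-periodically on $t$. We call it the {\bf forcing}. The free Kirchhoff--Routh system is the case $K = \frac12 \sum \Gamma_i^2 {\mc R}(z_i)$, where ${\mc R}$ is the Robin function (see \cite{BK}). Stirring by a background flow with stream function $\psi_t$ adds the term $\sum \Gamma_i \psi_t(z_i)$. A $T$-periodic solution is a loop in the configuration space $U$ of $N$ distinct labelled points of $\Sigma$, and its free homotopy class is its {\bf braid type}.

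Two classical subjects meet in this system. The first begins with the Poincar\'e--Birkhoff theorem and continues with the work of Conley--Zehnder \cite{CZ}, Floer \cite{Floer} and Hofer \cite{Hofer} on the Arnold conjecture. There topology produces periodic solutions for every periodic Hamiltonian on a closed manifold. The second is the search for periodic motions of prescribed braid type in the planar $N$-body problem. For strong forces Montgomery \cite{Montgomery} realized a large class of braids by minimizing the action. For the Newtonian three-body problem see Moeckel--Montgomery \cite{MM}.

Neither theory covers (\ref{eq:vortex}). The system has first order, so its action cannot be minimized. Its phase space is incomplete and its Hamiltonian is singular. Bartsch--Dai--Gebhard \cite{BDG}, writing about planar domains, point out that standard critical point theory and Floer theory both fail for the vortex problem.

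The known periodic solutions are accordingly of special kinds. In planar domains, Bartsch--Dai \cite{BD} and Bartsch--Gebhard \cite{BG} found branches which emanate from one tightly rotating cluster. Gebhard \cite{Gebhard} superposed several clusters on an equilibrium, for small periods and under nondegeneracy assumptions. Two vortices are treated in \cite{BS, FW}, and dipoles on closed surfaces in \cite{BP}. For positive circulations on the plane and the sphere, Wang \cite{Wang1, Wang2} used symplectic capacities and holomorphic spheres to find (relative) periodic orbits on dense sets of energy levels, without prescribing the period or the braid. Braids of vortex motions were studied by Boyland--Stremler--Aref \cite{BSA} and, numerically, by Smith \cite{Smith}. All of these works concern autonomous systems. We answer the following question, which combines the two subjects above.

\begin{question}
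Call a braid type {\bf forced} if, for every $T$-periodic forcing $K$, the system (\ref{eq:vortex}) has a $T$-periodic solution of this type. Which braid types are forced, and by how many solutions are they realized?
\end{question}

\subsection{Main results}

Throughout, $\Sigma$ has genus $g \geq 1$, $N \geq 2$, and all $\Gamma_i$ are positive. The metric and the period $T>0$ are arbitrary.

A family ${\mc S}$ of subsets of $\{1, \ldots, N\}$, each with at least two elements, is {\bf nested} if any two members are disjoint or one contains the other. Choose points $p_1, \ldots, p_N \in \Sigma$ and discs $B_S \subset \Sigma$, $S \in {\mc S}$, nested in the same pattern, with $p_i \in B_S$ exactly when $i \in S$. Turning the points in $B_S$ once counterclockwise gives a pure braid $t_S$, and these braids commute. For integers $k_S \geq 1$, the braid type of $\prod t_S^{k_S}$ depends only on $({\mc S}, k)$. We call it a {\bf positive multitwist}. The trivial braid is the case ${\mc S} = \emptyset$.

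\begin{thm}\label{thm:main}
A braid type is forced if and only if it is a positive multitwist. Every other braid type is excluded by some time-independent $K$.
\end{thm}

Thus every hierarchy of clusters within clusters, with any positive numbers of turns, occurs with every period and survives every stirring. In particular (\ref{eq:vortex}) always has infinitely many $T$-periodic solutions.

The maximal members of ${\mc S}$, together with the singletons which they do not cover, are called {\bf blocks}. Let $m$ be their number. In the same way each $S \in {\mc S}$ is partitioned into its {\bf children}, which are the maximal members of ${\mc S}$ strictly contained in $S$ and the remaining singletons. Let $q_S \geq 2$ be their number. Then $m + \sum (q_S - 1) = N$.

\begin{thm}\label{thm:count}
Let $\beta$ be a positive multitwist. For every $K$, there are at least $N+1$ solutions of (\ref{eq:vortex}) with period $T$ and type $\beta$. If all such solutions are nondegenerate, their number is at least
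\begin{align*}
2^m \prod_{S \in {\mc S}} q_S! \ \geq\ 2^N.
\end{align*}
\end{thm}

Solutions are counted as parametrized loops, and nondegenerate means that $1$ is not a Floquet multiplier. For the trivial braid all of the homology of $U$ contributes. Let ${\rm cl}(U)$ be the largest number of classes of positive degree in $H^*(U; {\mb Z}_2)$ with nonzero product.

\begin{thm}\label{thm:arnold}
For every $K$, there are at least ${\rm cl}(U)+1$ solutions of (\ref{eq:vortex}) with period $T$ and trivial braid type. If all of them are nondegenerate, their number is at least $\dim H_*(U; {\mb Z}_2)$.
\end{thm}

For $g \geq 2$ the last number is at least $|\chi(U)| = (2g-2)(2g-1) \cdots (2g+N-3)$.

We do not treat the sphere, surfaces with boundary, circulations of both signs, or the coupling of vortices to harmonic flows studied in \cite{GGK}. The forcing which excludes a braid in Theorem \ref{thm:main} contains many-body terms, and we do not decide whether stirring alone can exclude it.

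\subsection{Difficulties near the collision set}

The natural first step is to cut off $H$ near the collision set $D \subset \Sigma^N$. This creates many new orbits, including orbits of the desired braid type. Moreover, energy is not conserved, so it does not keep the true orbits away from $D$. We need a bound which is independent of the cut-off.

Near $D$ the singular part $H_0$ of $H$ is, up to a smooth term, the real part of a multivalued holomorphic function. Its Hamiltonian flow is the gradient flow of a conjugate function. Hence $\int |\nabla H_0|^2 dt$ along an orbit equals a topological term plus errors. This way of bounding the gradient of a holomorphic potential in $L^2$, and of absorbing a perturbation of lower order, is used for the Witten equation by Fan--Jarvis--Ruan \cite{FJR} and Tian--Xu \cite{TX}. In our case one error is the integral of a $2$-form over a disc spanning the orbit, and a priori it is quadratic in the length. We reduce it to a linear term by showing that a vortex needs a definite amount of time to cross an empty annulus, however fast it moves inside its cluster. The proof uses the symmetrization of Delort \cite{Delort} and Schochet \cite{Schochet}. The outcome is an action gap between true and artificial orbits (Theorem \ref{thm:gap}).

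To find orbits below the gap we deform holomorphic discs which have boundary on a Lagrangian torus and prescribed contact with the diagonals. Lagrangian boundary conditions were used to find noncontractible orbits by Gatien--Lalonde \cite{GL}. Tangency to a divisor as a way of selecting orbits appears in the log PSS map of Ganatra--Pomerleano \cite{GP} and in the work of Tonkonog \cite{Tonkonog}. Here $D$ need not be ample or have normal crossings. The cup-length argument follows Schwarz \cite{Schwarz} and Albers--Hein \cite{AH}. A Floer theory for braids of noninteracting particles in a disc is due to van den Berg--Ghrist--Vandervorst--W\'ojcik \cite{BGVW}.

The converse has a different difficulty. A smooth forcing cannot cancel the interaction at very small distances, where clusters may move in complicated braids. We use the forcing to replace the interaction at intermediate scales by a hierarchical one, all of whose orbits of bounded winding are multitwists.

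\subsection{Organization of the paper}

Section \ref{sec:setup} contains the set-up and some local calculations. In Section \ref{sec:bounds} we prove the uniform bounds. In Section \ref{sec:discs} we construct the moduli spaces of discs and prove their compactness. Theorems \ref{thm:count} and \ref{thm:arnold} are proved in Section \ref{sec:existence}, and Section \ref{sec:converse} completes the proof of Theorem \ref{thm:main}. Appendix \ref{sec:appendix} records the standard facts about Floer's equation which we use.

\section{The vortex equation and its braids}\label{sec:setup}

\subsection{The phase space}

Let $\sigma$ be the area form of $\Sigma$. We write
\begin{align*}
M = \Sigma^N, \quad \omega = \sum_i \Gamma_i \sigma(z_i), \quad \Delta_{ij} = \{ z_i = z_j \}, \quad D = \bigcup_{i<j} \Delta_{ij}, \quad U = M \setminus D.
\end{align*}
Let $J$ be the product complex structure. Gradients and lengths in $M$ refer to $\omega(\cdot, J \cdot)$. The Hamiltonian vector field is given by $\iota_{X_H} \omega = dH$, so that $X_H = -J \nabla H$. With
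\begin{align*}
H_0 = \sum_{i<j} \Gamma_i \Gamma_j G(z_i, z_j),
\end{align*}
the system (\ref{eq:vortex}) reads $\dot z = X_{H_0} + X_{K_t}$. Rescaling time, and replacing $\Gamma_i$ by $T\Gamma_i$ and $K_t$ by $T^2 K_{Tt}$, we assume that $T=1$. We put $S^1 = {\mb R}/{\mb Z}$.

We only use the following property of $G$.

\begin{hyp}\label{hyp:G}
$G$ is symmetric and smooth off the diagonal, and in each holomorphic chart $G(z,w) + \frac{1}{2\pi} \log |z-w|$ is smooth.
\end{hyp}

The Green's function satisfies it by elliptic regularity, since the Laplacian of this expression in either variable is smooth. In particular $H_0$ is bounded below and tends to $+\infty$ at $D$.

\subsection{Braids}

The universal cover of $M$ is contractible. Therefore, if a loop $x$ in $M$ bounds a disc $v$, the area $a(x) = \int v^* \omega$ is independent of $v$. If $x$ lies in $U$, so are the intersection numbers $n_{ij}(x) = v \cdot \Delta_{ij}$, and these depend only on the braid type. For the multitwist $({\mc S}, k)$,
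\begin{align*}
n_{ij} = \sum_{S \ni i,j} k_S.
\end{align*}

Given a configuration $z$ and a set $S$ of indices, $\diam S$ denotes the diameter of $\{z_i\}_{i \in S}$. We call $S$ {\bf $\delta$-isolated} if
\begin{align*}
\diam S \leq \delta\, d(z_i, z_j) \quad \text{for all } i \in S,\ j \notin S.
\end{align*}
For $\delta < 1$ the $\delta$-isolated sets with at least two elements form a nested family. Indeed, if $S$ and $S'$ overlap and neither contains the other, then $\diam S \leq \delta \diam S' \leq \delta^2 \diam S$.

For $z \in {\mb C}^N$ let $\Gamma_S = \sum_{i \in S} \Gamma_i$ and $c_S = \Gamma_S^{-1} \sum_{i \in S} \Gamma_i z_i$. Define $(P_S z)_i = z_i - c_S$ for $i \in S$, and $(P_S z)_i = 0$ otherwise. For $S$ in a nested family the $P_S$ are commuting projections.

\begin{lemma}\label{lem:model}
Suppose that every $S \in {\mc S}$ is $\delta$-isolated in a configuration $p \in {\mb C}^N$, and let $y(t) = \exp ( 2\pi \ii t \sum k_S P_S )\, p$. Then
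\begin{align}\label{eq:model}
y_i(t) - y_j(t) = e^{2\pi \ii n_{ij} t} (p_i - p_j) \big( 1 + O(\delta) \big).
\end{align}
For small $\delta$, the loop $y$ represents the multitwist $({\mc S}, k)$.
\end{lemma}

\begin{proof}
Apply last the rotations for which $S$ contains both $i$ and $j$. They multiply $y_i - y_j$ by $e^{2\pi \ii n_{ij} t}$. The other rotations move $p_i$ by at most $C \diam S' \leq C \delta |p_i - p_j|$, where $S'$ is the largest member containing $i$ but not $j$. The same holds for $p_j$. This proves (\ref{eq:model}).

The argument also applies when each $S$ is turned through its own angle. So the whole torus generated by the rotations is free of collisions, and $y$ is homotopic to the concatenation of the loops $\exp(2\pi \ii t k_S P_S)p$. These are the braids $t_S^{k_S}$ for the discs with centers $c_S$ and radii $2 \diam S$.
\end{proof}

The lemma applies equally to configurations distributed over several disjoint charts, provided each $S \in {\mc S}$ lies in one chart.

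\subsection{Local calculations}

For $\phi \in C^\infty(\Sigma)$ write $\Phi(z) = \sum \Gamma_i \phi(z_i)$. Then $X_\Phi = (V(z_1), \ldots, V(z_N))$, where $V$ is the Hamiltonian vector field of $\phi$ on $\Sigma$. Define a $1$-form on $U$ by
\begin{align*}
\alpha = dH_0 \circ J = \langle X_{H_0}, \cdot \rangle.
\end{align*}

\begin{lemma}\label{lem:local}
\hspace{1em}
\begin{enumerate}
\item $|\nabla H_0| \to \infty$ at $D$.
\item $|d\Phi (X_{H_0})| \leq C \| \phi \|_{C^2}$ on $U$.
\item $d\alpha$ extends to a smooth closed form $\theta$ on $M$. If a loop $x$ in $U$ bounds a disc $v$ in $M$, then
\begin{align*}
\int_x \alpha = \int v^* \theta + \sum_{i<j} \Gamma_i \Gamma_j n_{ij}(x).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\rho$ be the least distance between two vortices, and start with a pair which realizes it. As long as the current set is not $\delta$-isolated, add a vortex which violates the condition. We arrive at a $\delta$-isolated set $S$ with $\diam S \leq C(\delta) \rho$. For small $\rho$ it lies in a chart. The vector $v = P_S z$ then satisfies $|v| \leq C(\delta) \rho$ and
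\begin{align*}
dH_0(v) = -\frac{1}{2\pi} \sum_{\{i,j\} \subset S} \Gamma_i \Gamma_j + O(\delta) + O(\diam S).
\end{align*}
Fixing $\delta$ small, we get $|\nabla H_0| \geq 1/(C\rho)$ for small $\rho$.

(2) We have $d\Phi(X_{H_0}) = -dH_0(X_\Phi)$. The singular part of the contribution of a pair is a constant multiple of ${\rm Re}\, \frac{V(z_i) - V(z_j)}{z_i - z_j}$, which is bounded by $C\|V\|_{C^1}$.

(3) Near the diagonal of $\Sigma^2$ we have, in a chart,
\begin{align}\label{eq:arg}
dG \circ J = \frac{1}{2\pi}\, d \arg (z - w) + (\text{a smooth form}).
\end{align}
Make $v$ transverse to each $\Delta_{ij}$ and apply Stokes' formula to each pair.
\end{proof}

\section{Uniform bounds on periodic orbits}\label{sec:bounds}

Fix $K$ and put $\ell = 4 \max |K| + 1$. Choose a smooth $\chi: {\mb R} \to [0,1]$ which equals $1$ on $(-\infty, 0]$, vanishes on $[\ell, \infty)$, and satisfies $|\chi'| \max |K| \leq 1/2$. Choose a smooth $f$ with $f(h) = h$ for $h \leq \ell$, with $0 < f' \leq 1$ on $(-\infty, \ell+1)$, and with $f' = 0$ on $[\ell+1, \infty)$. For large $c$ define
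\begin{align*}
H^c_t = c + f(H_0 - c) + \chi(H_0 - c) K_t.
\end{align*}
This is a smooth function on $M$, and it equals $H_t$ on $\{H_0 \leq c\}$. It takes its maximal value $c_\infty > c$ exactly on the closed neighborhood
\begin{align*}
Q = D \cup \{ H_0 \geq c + \ell + 1 \}
\end{align*}
of $D$. For a loop $x$ which is contractible in $M$, its action is
\begin{align*}
{\mc A}(x) = a(x) + \int_0^1 H^c_t(x(t))\, dt.
\end{align*}
Let ${\mc P}_\beta$ be the set of $1$-periodic solutions of (\ref{eq:vortex}) of type $\beta$. The main result of this section is the following.

\begin{thm}\label{thm:gap}
Let $\beta$ be a braid type which is contractible in $M$. There is a constant $C_1$ such that the following holds for all $c \geq C_1$.
\begin{enumerate}
\item Every $x \in {\mc P}_\beta$ lies in $\{H_0 < C_1\}$ and has $|{\mc A}(x)| \leq C_1$.
\item Let $x$ be a $1$-periodic orbit of $H^c$ which is a uniform limit of loops of type $\beta$. Then either $x \in {\mc P}_\beta$ or ${\mc A}(x) \geq c - C_1$.
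\item If $\beta$ is trivial, an orbit as in (2) either lies in ${\mc P}_\beta$ or has ${\mc A}(x) = c_\infty$.
\end{enumerate}
\end{thm}

\subsection{Crossing an empty annulus}

\begin{defn}
A path $x: [0,1] \to U$ is {\bf $\kappa$-slow} if
\begin{align*}
\Big| \frac{d}{dt} \sum_i \Gamma_i \phi(x_i(t)) \Big| \leq \kappa \|\phi\|_{C^2} \quad \text{for all } \phi \in C^\infty(\Sigma).
\end{align*}
\end{defn}

This condition does not bound the speed of $x$. It does bound the displacement.

\begin{prop}\label{prop:slow}
The lifts of a $\kappa$-slow path to the universal cover of $M$ have diameter at most $C(\kappa)$. If $x$ is a $\kappa$-slow loop which is contractible in $M$, then
\begin{align}\label{eq:slow}
|a(x)| + \Big| \int_x \alpha - \sum_{i<j} \Gamma_i \Gamma_j n_{ij}(x) \Big| \leq C(\kappa) \int_0^1 |\dot x|\, dt.
\end{align}
\end{prop}

\begin{proof}
Choose $r$ so that $2(N+1)r$ is less than the injectivity radius of $\Sigma$. Fix $i$ and $t_0$. One of the $N$ annuli
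\begin{align*}
\{ lr < d(\cdot, x_i(t_0)) < (l+1) r \}, \qquad l = 1, \ldots, N,
\end{align*}
contains no vortex at time $t_0$. Take $\phi \geq 0$ supported in it and equal to $1$ on its middle circle, with $\|\phi\|_{C^2} \leq C$. Then $\Phi(x(t_0)) = 0$, whereas $\Phi \geq \min \Gamma_j$ whenever a vortex lies on the middle circle. Hence $x_i$ stays inside this circle for a time $\min \Gamma_j/(2C\kappa)$. Dividing $[0,1]$ into intervals of at most this length proves the first assertion.

If $x$ is contractible, it therefore has a lift inside a compact set which depends only on $\kappa$. On the universal cover, $\omega$ and $\theta$ have primitives, and these are bounded on this set. Now (\ref{eq:slow}) follows from Lemma \ref{lem:local}(3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

Consider a loop of type $\beta$ which satisfies
\begin{align}\label{eq:lambda}
\dot x = \lambda(t) X_{H_0}(x) + v(t), \qquad 0 \leq \lambda \leq 2, \qquad |v| \leq 2 \lambda \max |X_K|.
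\end{align}
The constants below may depend on $K$ and $\beta$, but not on $c$. By Lemma \ref{lem:local}(2), $x$ is $\kappa$-slow for a uniform $\kappa$. Put $I = \int \lambda |\nabla H_0|^2 dt$. Since $\alpha(\dot x) \geq \lambda |\nabla H_0|^2 - |v| |\nabla H_0|$, (\ref{eq:slow}) gives
\begin{align*}
I \leq \sum_{i<j} \Gamma_i \Gamma_j n_{ij} + C \int_0^1 \lambda \big( |\nabla H_0| + 1 \big) dt \leq C + C \sqrt{I}.
\end{align*}
So $I$, the length of $x$, and $|a(x)|$ are bounded.

Suppose in addition that $\lambda \geq 1/2$. Then $\int |\nabla H_0|^2 dt \leq C$, so Lemma \ref{lem:local}(1) gives $H_0(x(t_0)) \leq C$ for some $t_0$. Since $|\frac{d}{dt} H_0(x)| \leq |v| |\nabla H_0|$, we obtain $\max H_0(x) \leq C$. The case $\lambda = 1$ proves (1).

Let $x$ be as in (2). If it meets $Q$, it is constant and its action is $c_\infty$. Otherwise it lies in $U$, and so it has type $\beta$. On the set $\{H_0 \geq c + \ell\}$ we have $X_{H^c} = f' X_{H_0}$, so this set is invariant.

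If $x$ lies outside this set, then (\ref{eq:lambda}) holds with $\lambda = 1 + \chi' K \geq 1/2$ and $v = \chi X_K$. Hence $H_0(x) < C_1 \leq c$, and $x \in {\mc P}_\beta$. If $x$ lies inside it, then (\ref{eq:lambda}) holds with $v = 0$ and a constant $\lambda \in (0,1]$. Hence ${\mc A}(x) \geq c - |a(x)| \geq c - C_1$. This proves (2).

If $\beta$ is trivial, then in the last case (\ref{eq:slow}) gives $\int |\nabla H_0|^2 dt \leq C \int |\nabla H_0| dt$. For large $c$ this contradicts Lemma \ref{lem:local}(1), which proves (3). \qed

\section{Discs with prescribed contact}\label{sec:discs}

In this section $\beta$ is the positive multitwist $({\mc S}, k)$.

\subsection{The Lagrangian tori}

Choose an annulus $A \subset \Sigma$ around a nonseparating curve, with coordinates $x + \ii y \in {\mb C}/{\mb Z}$, $|y| < y_0$, in which $\sigma = dx \wedge dy$. After shrinking $A$, choose a complex structure on $\Sigma$ which induces the given orientation and is standard on $A$. Let $J_0$ be the corresponding product structure on $M$. It is compatible with $\omega$, and each $\Delta_{ij}$ is a complex hypersurface.

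A {\bf binary refinement} of ${\mc S}$ is a nested family ${\mc T} \supset {\mc S}$ with the same blocks, in which every $V \in {\mc T}$ has exactly two children $V'$, $V''$. It has $N-m$ members. The centers $c_B$ of the blocks and the differences $\xi_V = c_{V'} - c_{V''}$ are linear coordinates on ${\mb C}^N$ (Jacobi coordinates), in which
\begin{align*}
\omega = \sum_B \Gamma_B\, \sigma(c_B) + \sum_{V \in {\mc T}} \frac{\Gamma_{V'} \Gamma_{V''}}{\Gamma_V}\, \sigma(\xi_V).
\end{align*}
For $i \neq j$ in the same block let $V(i,j)$ be the smallest member of ${\mc T}$ which contains both. Then
\begin{align}\label{eq:jacobi}
z_i - z_j = \pm \xi_{V(i,j)} + \big( \text{a linear combination of the } \xi_W \text{ with } W \subsetneq V(i,j) \big).
\end{align}

Fix distinct heights $y_B \in (-y_0/2, y_0/2)$ and a small $\delta > 0$. Define
\begin{align*}
\wt L = \big\{ {\rm Im}\, c_B = y_B,\ |\xi_V| = \delta^{N+1-|V|} \ \text{ for all } B \text{ and } V \big\}.
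\end{align*}
Its image $L = L_{\mc T}$ in $A^N$ is an embedded Lagrangian $N$-torus contained in $U$. Every member of ${\mc T}$ is $O(\delta)$-isolated on $L$.

Put $d_V = \sum_{S \supset V} k_S$, so that $n_{ij} = d_{V(i,j)}$. Each point of $L$ determines a {\bf model disc} ${\mb D} \to M$, on which the $c_B$ are constant and
\begin{align}\label{eq:disc}
\xi_V(\zeta) = \xi_V(1)\, \zeta^{d_V}.
\end{align}
Since $P_S$ is the projection onto the coordinates $\xi_V$ with $V \subset S$, the boundary of a model disc is the loop of Lemma \ref{lem:model}. It has type $\beta$. Let $E_0$ be the area of a model disc.

\begin{lemma}\label{lem:nodisc}
A disc in $U$ with boundary on $L$ has zero symplectic area.
\end{lemma}

\begin{proof}
Its boundary is contractible in $M$, so the centers $c_B$ do not wind around $A$. By (\ref{eq:jacobi}) the winding number of $\xi_{V(i,j)}$ along the boundary equals the intersection number with $\Delta_{ij}$, which is zero. So the boundary is contractible in $L$. As $L$ is Lagrangian and $\pi_2(M) = 0$, the area vanishes.
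\end{proof}

\subsection{The moduli spaces}

Let $b = E_0 + \max_{S^1 \times L} |H| + 1$. Fix $c > 2C_1$ so large that, for each of the finitely many ${\mc T}$,
\begin{align}\label{eq:c}
L \subset \{H_0 < c\}, \qquad b < c - C_1.
\end{align}
Let $\eta: {\mb R} \to [0,1]$ be smooth and nondecreasing, with $\eta = 0$ on $(-\infty, -1]$ and $\eta = 1$ on $[0, \infty)$. Let $J^r_t$, $(r,t) \in [0,1] \times S^1$, be compatible almost complex structures which equal $J_0$ for $r = 0$ and on $Q$. For $R \geq -1$ and $s \leq 0$ put
\begin{align*}
{\sf H}_{s,t} = \eta(s+R) H^c_t + h_{R,s,t}.
\end{align*}
Here $h$ is a smooth perturbation with $|\partial_s h| \leq 1$. It vanishes on $Q$, for $R = -1$, and for $s \notin (-1,0)$.

Use the coordinate $\zeta = e^{2\pi(s + \ii t)}$ on ${\mb D}$. Let ${\mc M}_R$ be the set of maps $u: ({\mb D}, \partial {\mb D}) \to (M, L)$ which satisfy the following conditions.
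\begin{enumerate}
\item[({\bf M1})] $\partial_s u + J_t^{\eta(s+R)} \big( \partial_t u - X_{{\sf H}_{s,t}}(u) \big) = 0$. In particular $u$ is $J_0$-holomorphic near $\zeta = 0$.
\item[({\bf M2})] The boundary loop of $u$ is homotopic in $L$ to that of a model disc.
\item[({\bf M3})] If $n_{ij} > 0$, the components $u_i$ and $u_j$ have the same $(n_{ij}-1)$-jet at $\zeta = 0$.
\end{enumerate}
Condition ({\bf M3}) defines a closed submanifold of the space of holomorphic jets. Indeed it is linear when one chart is used for all the components in a block.

\begin{thm}\label{thm:moduli}
\hspace{1em}
\begin{enumerate}
\item For $u \in {\mc M}_R$, every loop $u(s, \cdot)$ lies in $U$ and has type $\beta$.
\item The energy $\iint |\partial_s u|^2 ds\, dt$ is at most $b + \max |H^c|$. If $R \geq 1$, then ${\mc A}(u(s, \cdot))$ is nondecreasing and at most $b$ for $s \in [-R,-1]$.
\item ${\mc M}_{-1}$ is the set of model discs. For generic $h$ and almost every $R$, the union of the ${\mc M}_{R'}$ with $-1 \leq R' \leq R$ is a compact cobordism between ${\mc M}_{-1} \cong L$ and ${\mc M}_R$.
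\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{thm:moduli}}

\subsubsection*{Intersections}
A solution is $J_0$-holomorphic near $u^{-1}(D)$. So it is either contained in $\Delta_{ij}$ or meets it in isolated points of positive multiplicity. The first case is excluded by the boundary condition. By ({\bf M2}) the total multiplicity is $n_{ij}$, and by ({\bf M3}) all of it occurs at $\zeta = 0$. This proves (1).

We also use the following consequence of Hurwitz's theorem, applied to the local holomorphic functions $u_i - u_j$.

\begin{lemma}\label{lem:hurwitz}
Let $u$ be a locally uniform limit of maps from a connected open Riemann surface to $U$, each of which is $J_0$-holomorphic where it takes values in the interior of $Q$. Then the image of $u$ lies either in $U$ or in $D$.
\end{lemma}

\begin{proof}
Each set $u^{-1}(\Delta_{ij})$ is closed, and it is open by Hurwitz's theorem.
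\end{proof}

\subsubsection*{Energy}
By ({\bf M1}),
\begin{align}\label{eq:energy}
\frac{d}{ds} \Big( a(u(s, \cdot)) + \int_0^1 {\sf H}_{s,t}(u)\, dt \Big) = \int_0^1 |\partial_s u|^2 dt + \int_0^1 (\partial_s {\sf H}_{s,t})(u)\, dt.
\end{align}
The expression in parentheses tends to $0$ as $s \to -\infty$, and it is at most $b-1$ at $s = 0$. Integrating proves (2).

\subsubsection*{The holomorphic discs}
We have $d_W \geq d_V$ for $W \subset V$. Also, $\xi_V$ is a convex combination of the differences $z_i - z_j$ with $i \in V'$ and $j \in V''$. Together with (\ref{eq:jacobi}), this shows that for a holomorphic germ in ${\mb C}^N$, condition ({\bf M3}) is equivalent to
\begin{align}\label{eq:order}
\xi_V = O(\zeta^{d_V}) \quad \text{for all } V \in {\mc T}.
\end{align}
So the model discs belong to ${\mc M}_{-1}$.

Conversely let $u \in {\mc M}_{-1}$. The universal cover of $A$ embeds as a strip in the universal cover of $\Sigma$, and $u$ lifts to a disc with boundary on $\wt L$. The complement of a closed substrip has two components, neither of which has compact closure. By the open mapping theorem, each component of the lift of $u$ stays in the strip. So the Jacobi coordinates are holomorphic functions on ${\mb D}$. Each $c_B$ has constant imaginary part on the boundary, hence is constant. Each $\xi_V$ is a constant multiple of a Blaschke product of degree $d_V$. In particular $|u_i - u_j| < 1$ within a block, so ({\bf M3}) holds for the lift as well. Then (\ref{eq:order}) gives (\ref{eq:disc}).

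The linearized operator at a model disc is a sum of scalar Cauchy--Riemann operators, with Maslov indices $0$ (for $c_B$) and $2d_V$ (for $\xi_V$). It is surjective. Up to a constant factor, the kernel of the summand for $V$ consists of the polynomials $\sum_{l=0}^{2d_V} b_l \zeta^l$ with $b_{2d_V-l} = -\overline{b_l}$. Their coefficients $b_0, \ldots, b_{d_V-1}$ are arbitrary. So (\ref{eq:order}) is a transverse constraint, and ${\mc M}_{-1} \cong L$ is regular.

\subsubsection*{Transversality and compactness}
Every solution maps a neighborhood of $\partial {\mb D}$ outside $Q$. By Lemma \ref{lem:trans}, the parametrized moduli space is a manifold of dimension $N+1$ for generic $h$.

It remains to exclude bubbles (see ({\bf F1}) in the appendix). There are no nonconstant holomorphic spheres, as $\pi_2(M) = 0$. A disc bubble is a limit of rescalings near $\partial {\mb D}$, and these avoid $D$ by (1). Its boundary lies on $L$, so by Lemma \ref{lem:hurwitz} it lies in $U$. By Lemma \ref{lem:nodisc} it is constant, which is a contradiction. Conditions ({\bf M2}) and ({\bf M3}) are closed, so (3) follows. \qed

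\section{Proof of the existence theorems}\label{sec:existence}

Homology and cohomology have coefficients in ${\mb Z}_2$. Let ${\mc L}_\beta$ be the space of continuous loops of type $\beta$. We regard $L_{\mc T}$ as a subset of ${\mc L}_\beta$ by taking boundaries of model discs.

\subsection{Cohomology classes on the loop space}

Let $x \in {\mc L}_\beta$ and let $i \neq j$ lie in the same block. The components of $x$ lift to loops in the plane $\wt\Sigma$. Given a lift $\wt x_i$, exactly one lift $\wt x_j$ has nonzero winding number around it. Indeed this is true for the model loops, and it is preserved under homotopy in $U$.

Fix a metric of constant curvature on $\Sigma$. The initial direction of the geodesic from $\wt x_i(0)$ to $\wt x_j(0)$ defines a continuous map $\nu_{ij}$ from ${\mc L}_\beta$ to the circle bundle $S\Sigma$ of tangent directions. Combine these maps with the evaluation $x \mapsto x(0)$ to get
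\begin{align*}
\pi: {\mc L}_\beta \to Y := M \times \prod S\Sigma.
\end{align*}

Choose $\gamma \in H^1(\Sigma)$ nonzero on the core of $A$. The Euler class of $S\Sigma$ is even, so some class in $H^1(S\Sigma)$ is nonzero on the fibre. Adding $\gamma$ if necessary, we may assume that it restricts to the class of the angle on $S\Sigma|_A = A \times S^1$. Let $a_{ij} \in H^1(Y)$ be this class on the factor of $\nu_{ij}$. For a block $B$, let $a_B \in H^1(Y)$ be $\gamma$ on one factor $\Sigma$ with index in $B$. By (\ref{eq:jacobi}), for small $\delta$,
\begin{align}\label{eq:classes}
\pi^* a_B |_{L_{\mc T}} = [{\rm Re}\, c_B], \qquad \pi^* a_{ij} |_{L_{\mc T}} = [\arg \xi_{V(i,j)}].
\end{align}
The right-hand sides form a basis of $H^1(L_{\mc T})$.

The next lemma uses the familiar planetary cycles in planar configuration spaces (see \cite{Sinha}).

\begin{lemma}\label{lem:rank}
The subspaces $\pi_* H_*(L_{\mc T})$, as ${\mc T}$ varies, span a subspace of $H_*(Y)$ of dimension at least $2^m \prod q_S!$.
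\end{lemma}

\begin{proof}
Fix $S \in {\mc S}$ with children $C_1, \ldots, C_q$, and pick $i_l \in C_l$. Consider the $q!$ sequences $p = (p_2, \ldots, p_q)$ with $0 \leq p_l < l$, and let $I(p) = \{l : p_l \neq 0\}$. To $p$ we attach the monomial $\prod_{l \in I(p)} a_{i_{p_l} i_l}$.

We also attach to $p$ a binary tree on the children. Start from the single leaf $C_1$. At step $l = 2, \ldots, q$, replace the leaf $C_{\max(p_l, 1)}$ by a new vertex whose children are that leaf and $C_l$. Consider the torus on which the angles of the vertices created at the steps in $I(p)$ vary, while the other angles are fixed.

For $j < l$, the smallest vertex containing $C_j$ and $C_l$ was created at a step $\leq l$, with equality only if $j = \max(p_l, 1)$. By (\ref{eq:classes}), if the monomial of $p'$ is nonzero on the torus of $p$, then $\sum_{I(p)} l \leq \sum_{I(p')} l$, with equality only if $p = p'$. For $p = p'$ the value is $1$. So the matrix of pairings is triangular and invertible.

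Make these choices independently for all $S$. For each block either let ${\rm Re}\, c_B$ vary or fix it, and correspondingly include or omit the factor $a_B$. We obtain $2^m \prod q_S!$ subtori of the tori $L_{\mc T}$ and equally many monomials. Their matrix of pairings is a tensor product of invertible matrices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

\subsubsection*{The general case}
We may assume that ${\mc P}_\beta$ is finite, possibly empty. Let ${\mc N} \subset {\mc L}_\beta$ be a union of disjoint contractible open neighborhoods of its elements. Fix one ${\mc T}$. By (\ref{eq:classes}), there are $a_1, \ldots, a_N \in H^1({\mc L}_\beta)$ whose product is nonzero on $L$.

By Theorem \ref{thm:moduli}(1), the maps $e_s(u) = u(s, \cdot)$ take ${\mc M}_R$ to ${\mc L}_\beta$, and they are homotopic to each other. By Theorem \ref{thm:moduli}(3), the product of the classes $e_0^* a_l$ is nonzero on ${\mc M}_R$ for almost every $R$. Put $s_l = -lR/(N+1)$ for $l = 1, \ldots, N$. The class $e_0^* a_l$ vanishes on the open set $e_{s_l}^{-1}({\mc N})$. So these $N$ sets do not cover ${\mc M}_R$, and there is $u_R \in {\mc M}_R$ with
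\begin{align*}
u_R(s_l, \cdot) \notin {\mc N}, \qquad l = 1, \ldots, N.
\end{align*}

Let $R \to \infty$. Along a subsequence, each $u_R(s_l + \cdot, \cdot)$ converges to a Floer cylinder $v_l$ for $H^c$, of finite energy and with action at most $b$. Along suitable sequences $s \to \pm\infty$, the loops $v_l(s, \cdot)$ converge to orbits $x_l^\pm$ of $H^c$. These orbits are limits of loops of type $\beta$. By (\ref{eq:c}) and Theorem \ref{thm:gap}(2) they belong to ${\mc P}_\beta$. Since $v_l(0, \cdot) \notin {\mc N}$, the cylinder $v_l$ depends on $s$. By monotonicity of the action,
\begin{align*}
{\mc A}(x_N^-) < {\mc A}(x_N^+) \leq {\mc A}(x_{N-1}^-) < \cdots \leq {\mc A}(x_1^-) < {\mc A}(x_1^+).
\end{align*}
So ${\mc P}_\beta$ has at least $N+1$ elements.

\subsubsection*{The nondegenerate case}
The set ${\mc P}_\beta$ is compact by Theorem \ref{thm:gap}(1), hence finite. Let $CF$ be the vector space which it generates. Choose Morse functions on $Y$ and on each $L_{\mc T}$. We count the following solutions, all of which are asymptotic to elements of ${\mc P}_\beta$ at their cylindrical ends.
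\begin{enumerate}
\item[(a)] Floer cylinders for $(H^c, J^1_t)$ with image in $U$. They define $\partial: CF \to CF$.
\item[(b)] Solutions $(-\infty, 0] \times S^1 \to U$ of the same equation with boundary on $L_{\mc T}$ as in ({\bf M2}), and with $u(0,0)$ in an unstable manifold of $L_{\mc T}$. They define a map $\Phi_{\mc T}$ from the Morse complex of $L_{\mc T}$ to $CF$.
\item[(c)] Solutions on ${\mb R} \times S^1$ with data $(\eta(s) H^c, J^{\eta(s)}_t)$ which extend over $\zeta = 0$, satisfy ({\bf M3}), and have $\pi(u(-1, \cdot))$ in a stable manifold of $Y$. They define a map $\Psi$ from $CF$ to the Morse complex of $Y$.
\end{enumerate}
As in Theorem \ref{thm:moduli}(1), the solutions in (c) meet $D$ at most at $\zeta = 0$, so the last condition makes sense. The map $\Psi$ does not depend on ${\mc T}$.

Each of these solutions maps a nonempty open set outside $Q$. So regularity is achieved by a generic choice of $J^1_t$ outside $Q$ and, in (b) and (c), by small domain-dependent perturbations which vanish on $Q$.

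We verify compactness up to breaking. The energies are bounded by (\ref{eq:energy}). Bubbles are excluded as in the proof of Theorem \ref{thm:moduli}. Along the cylindrical ends, the action is at most $\max(b, C_1) < c - C_1$. Every orbit at which a sequence breaks is a limit of loops of type $\beta$, so it lies in ${\mc P}_\beta$ by Theorem \ref{thm:gap}(2). By Lemma \ref{lem:hurwitz}, the pieces of a broken limit avoid $D$ away from $\zeta = 0$. Thus they are again of the kinds (a), (b), (c). The same holds for sequences in ${\mc M}_R$ with $R \to \infty$.

By ({\bf F3}), $\partial^2 = 0$, and $\Phi_{\mc T}$ and $\Psi$ are chain maps. The spaces ${\mc M}_R$, $R \geq -1$, with the evaluations $u(0,0)$ and $\pi(u(-R-1, \cdot))$, give a chain homotopy from $\Psi \Phi_{\mc T}$ to the map defined by ${\mc M}_{-1}$. The latter induces $\pi_*: H_*(L_{\mc T}) \to H_*(Y)$. So on homology the image of $\Psi$ contains every $\pi_* H_*(L_{\mc T})$. By Lemma \ref{lem:rank}, $\dim CF \geq 2^m \prod q_S!$. Finally $q! \geq 2^{q-1}$, so this number is at least $2^N$. \qed

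\subsection{Proof of Theorem \ref{thm:arnold}}

Let $\beta$ be trivial. We replace the boundary condition by a point constraint.

By Lemma \ref{lem:local}(1), a high sublevel set $W$ of $H_0$ is a compact manifold with boundary, and there is a smooth homotopy equivalence $r$ from $U$ to the interior of $W$. Let $Y$ be the double of $W$. It retracts onto $W$, so $r_*: H_*(U) \to H_*(Y)$ is injective. Put $\pi(x) = r(x(0))$. By Thom's theorem \cite{Thom}, every class in $H_*(U)$ is represented by a smooth map $\iota: Z \to U$ from a closed manifold. Fix such maps for a basis, and take $c > 2C_1$ so large that their images lie in $\{H_0 < c\}$.

For $R \geq -2$ put $\eta_R(s) = \eta(s+R)\eta(-s)$. Let ${\mc M}_R$ now consist of the pairs $(u, z)$ where $u: {\mb C} \cup \{\infty\} \to M$ solves Floer's equation with data $(\eta_R H^c, J^{\eta_R}_t)$, $z \in Z$, and $u(\infty) = \iota(z)$. For transversality we add a small Hamiltonian perturbation in the region $s > 1$, vanishing on $Q$ and for $R = -2$.

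Such a sphere is null-homotopic and is not contained in $D$. By positivity of intersections it avoids $D$. The energy is bounded and no bubbles occur. The space ${\mc M}_{-2} \cong Z$ consists of constant maps, and it is regular.

We need a replacement for the bound ${\mc A} \leq b$. For $R \geq 0$, and without the perturbation, integration of (\ref{eq:energy}) over $s \geq 0$ gives
\begin{align}\label{eq:top}
c_\infty - {\mc A}(u(0, \cdot)) = \iint_{s \geq 0} |\partial_s u|^2 ds\, dt + \iint_{s \geq 0} \eta'(-s) \big( c_\infty - H^c_t(u) \big) ds\, dt.
\end{align}
Both terms are nonnegative. If the first one tends to zero along a sequence of solutions, then a subsequence converges on $\{s > 0\} \cup \{\infty\}$ to a constant in $\iota(Z)$. There $H^c < c_\infty$, so the second term has a positive limit. The same argument applies along a sequence of perturbations tending to zero. Hence there is $\epsilon > 0$ such that, for small perturbations,
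\begin{align*}
{\mc A}(u(s, \cdot)) \leq c_\infty - \epsilon \qquad \text{for } -R \leq s \leq 0.
\end{align*}
This also holds for $R = \infty$, that is, for planes with data $\eta(-s) H^c$ and with $u(\infty) \in \iota(Z)$. By Theorem \ref{thm:gap}(3), all breaking takes place at elements of ${\mc P}_\beta$.

Both parts of the preceding proof now apply, with $Z$ in place of $L$ and these planes in place of (b). A nonzero product of ${\rm cl}(U)$ classes of positive degree is nonzero on one of the manifolds $Z$. So the first part gives ${\rm cl}(U)+1$ solutions. In the second part, the image of $\Psi$ on homology contains $r_* H_*(U)$. This gives $\dim CF \geq \dim H_*(U)$. \qed

\section{Braids which are not forced}\label{sec:converse}

Theorem \ref{thm:main} follows from Theorem \ref{thm:count} and the next result.

\begin{thm}\label{thm:converse}
If $\beta$ is not a positive multitwist, there is $K \in C^\infty(M)$ for which ${\mc P}_\beta$ is empty.
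\end{thm}

\subsection{A hierarchical Hamiltonian}

Let ${\mc R}(x) = \lim_{y \to x} ( G(x,y) + \frac{1}{2\pi} \log d(x,y) )$, and define
\begin{align*}
e(x,y) = \exp \big( -4\pi G(x,y) + 2\pi {\mc R}(x) + 2\pi {\mc R}(y) \big).
\end{align*}
In a holomorphic chart with metric $\mu(z) |dz|^2$ we have $e = |z-w|^2 \mu(z,w)$, where $\mu(z,w)$ is smooth and positive, and $\mu(z,z) = \mu(z)$. So $e$ is smooth on $\Sigma^2$ and comparable to $d^2$.

For $\varepsilon > 0$ let $G_\varepsilon = -\frac{1}{4\pi} \vartheta(\log e)$. Here $\vartheta$ is smooth with $0 \leq \vartheta' \leq 1$, it is the identity near $-\infty$, and it is constant on $[2 \log \varepsilon, \infty)$. The difference $G_\varepsilon - G$ is smooth and can be absorbed into $K$. {\it From now on $H_0$ and $\alpha$ are formed with $G_\varepsilon$.} This kernel satisfies Hypothesis \ref{hyp:G}, so Lemma \ref{lem:local} and Proposition \ref{prop:slow} remain valid.

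For small $\tau > 0$ and $2 \leq l \leq N$ put $\epsilon_l = \tau^{2^{N+1} - 2^l}$. Then
\begin{align}\label{eq:eps}
\epsilon_l \leq \tau^4, \qquad \epsilon_l = \tau^2 \sqrt{\epsilon_{l+1} \epsilon_2} \quad \text{for } l < N.
\end{align}
For each set $S$ of at least two indices define
\begin{align*}
I_S = \frac{1}{\Gamma_S} \sum_{\{i,j\} \subset S} \Gamma_i \Gamma_j\, e(z_i, z_j), \qquad w_S = \frac{\epsilon_{|S|}}{I_S}.
\end{align*}
The function $I_S$ is comparable to $(\diam S)^2$. Put
\begin{align*}
w = \sum_S w_S, \qquad F = -\frac12 \sum_S \epsilon_{|S|} \log I_S.
\end{align*}
We need three facts about $F$. They are proved in Subsections \ref{sub:small}--\ref{sub:orbits}.

\begin{lemma}\label{lem:small}
If $\varepsilon$ is small enough, there is $\kappa$ such that the following holds for all small $\tau$. Every loop in $U$ which satisfies
\begin{align}\label{eq:mixed}
\dot x = \chi(t) X_F + \lambda(t) X_{H_0}, \qquad 0 \leq \chi \leq 1, \quad 0 \leq \lambda \leq 2,
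\end{align}
is $\kappa$-slow and contractible in $M$.
\end{lemma}

We fix such an $\varepsilon$. The constants below are independent of $\tau$.

\begin{lemma}\label{lem:relative}
We have $|X_F| \leq C\tau(w+1)$. If $z_i$ and $z_j$ are close enough to lie in one chart of a fixed finite atlas of convex holomorphic charts, then
\begin{align}\label{eq:relative}
(X_F)_i - (X_F)_j = (z_i - z_j) \Big( \ii \sum_{S \ni i,j} w_S + O\big( \tau(w+1) \big) \Big).
\end{align}
Moreover there is $c_0 > 0$ such that $\alpha(X_F) \geq 2 c_0 w - C\tau(w+1)$.
\end{lemma}

\begin{prop}\label{prop:orbits}
Let $x^\nu$ be $1$-periodic orbits of $F$ for parameters $\tau_\nu \to 0$, and suppose that $\int_0^1 w(x^\nu)\, dt$ is bounded. Then along a subsequence their braid types are positive multitwists.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Given $\tau$, let $F_* > 0$ be large. Choose $c$ so that $F \geq F_*$ on $\{H_0 \geq c\}$. Choose a smooth $\psi$ with $\psi = 0$ on $(-\infty, c]$, $0 \leq \psi' \leq 1$, and $\psi' = 1$ on $[c+1, \infty)$. Take $c' \geq c+1$ with $\psi(c') \geq F_*$. Finally choose a smooth $\chi: {\mb R} \to [0,1]$ which equals $1$ on $(-\infty, c']$, vanishes near $+\infty$, and satisfies $|\chi'(H_0) F| \leq 1/2$. This is possible because $|F| \leq C H_0$ near $D$ and $\int^\infty dh/h = \infty$. Put
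\begin{align*}
H = \chi(H_0) F + \psi(H_0).
\end{align*}
Then $H - H_0$ is constant near $D$, so it is an admissible forcing. The orbits of $H$ satisfy (\ref{eq:mixed}) with $\lambda = \psi' + \chi' F$, and $\chi + \lambda \geq 1/2$ everywhere.

Suppose that $x$ is a $1$-periodic orbit of type $\beta$. By Lemma \ref{lem:small} and Proposition \ref{prop:slow}, $\int (\alpha(\dot x) - C|\dot x|) dt$ is bounded above by a constant $C_\beta$. By Lemma \ref{lem:relative}, for small $\tau$,
\begin{align}\label{eq:budget}
\int_0^1 \Big( \chi \cdot (c_0 w - 1) + \lambda \big( |\nabla H_0|^2 - C |\nabla H_0| \big) \Big) dt \leq C_\beta.
\end{align}
The constants here are independent of $\tau$, $F_*$ and the cut-off functions.

We have $H \geq F_*$ on $\{H_0 \geq c\}$, and $H = F$ elsewhere. Since $H$ is conserved, an orbit which meets $\{H_0 \geq c\}$ stays in $\{F \geq F_*\}$. On the latter set, $w$ and $|\nabla H_0|$ are as large as we please if $F_*$ is large. So we can choose $F_*$, depending on $\tau$, such that (\ref{eq:budget}) excludes these orbits.

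With this choice $x$ is an orbit of $F$, and (\ref{eq:budget}) gives $\int w\, dt \leq (C_\beta + 1)/c_0$. If such an $x$ existed for arbitrarily small $\tau$, then $\beta$ would be a positive multitwist by Proposition \ref{prop:orbits}. Hence there is none when $\tau$ is small.
\end{proof}

\subsection{Proof of Lemma \ref{lem:small}}\label{sub:small}

Let $V$ be a vector field on $\Sigma$. In a chart,
\begin{align*}
d \log e\, \big( V(z), V(w) \big) = 2\, {\rm Re}\, \frac{V(z) - V(w)}{z - w} + d \log \mu\, \big( V(z), V(w) \big).
\end{align*}
This is bounded by $C \|V\|_{C^1}$, and the same bound is clear for pairs which are not close. Hence $|dI_S(X_\Phi)| \leq C \|\phi\|_{C^2} I_S$, and
\begin{align}\label{eq:Fslow}
|d\Phi(X_F)| \leq C \tau \|\phi\|_{C^2}.
\end{align}
Together with Lemma \ref{lem:local}(2), this shows that $x$ is $\kappa$-slow.

Let ${\sf S}_V$ be the Lie derivative of the metric along $V$. Taylor expansion of the same formula gives
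\begin{align}\label{eq:strain}
\big| d \log e\, \big( V(z), V(w) \big) \big| \leq C |{\sf S}_V(z)| + C \|V\|_{C^2}\, d(z,w).
\end{align}
If $V$ is the Hamiltonian vector field of $\phi$, then $|{\sf S}_V|$ is bounded by a multiple of the norm of the trace-free Hessian of $\phi$. For $\phi = d(\cdot, p)^2$ this gives $|{\sf S}_V| \leq C \phi$ near $p$.

Let $r_0$ be less than the injectivity radius, let $\Lambda$ be large, and put $r_l = \Lambda^{-l} r_0$. For some $l \leq \binom{N}{2}$, no distance $d(x_i(0), x_j(0))$ lies in $(r_{l+1}, r_l)$. At time zero the vortices then fall into groups of diameter at most $r_{l+1}$, at mutual distances at least $r_l$. Pick the initial position $p$ of one vortex in each group. Take $\phi$ equal to $d(\cdot, p)^2$ on each ball $B(p, r_l/4)$, with $\|\phi\|_{C^3} \leq C(\Lambda)$.

Only pairs with $e \leq \varepsilon^2$ contribute to $dH_0$. So by (\ref{eq:Fslow}) and (\ref{eq:strain}), as long as all the vortices remain in these balls,
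\begin{align*}
\frac{d}{dt} \Phi(x) \leq C \Phi(x) + C(\Lambda)(\varepsilon + \tau), \qquad \Phi(x(0)) \leq C \Lambda^{-2} r_l^2,
\end{align*}
where $C$ is independent of $\Lambda$, $\varepsilon$ and $\tau$. Choose $\Lambda$ large, and then $\varepsilon$ and $\tau$ small. Gronwall's inequality gives $\Phi(x) < (r_l/4)^2 \min \Gamma_i$ up to time $1$. So no vortex leaves its ball, and $x$ is contractible in $M$. \qed

\subsection{Proof of Lemma \ref{lem:relative}}

We claim that
\begin{align}\label{eq:hierarchy}
w_S \diam S \leq C \tau (w+1), \qquad\quad w_S \frac{\diam S}{d(z_i, z_j)} \leq C \tau w \quad (i \in S,\ j \notin S).
\end{align}
The first inequality holds because $w_S \diam S \leq C \sqrt{\epsilon_{|S|} w_S}$. For the second, write $r = \diam S$ and $d = d(z_i, z_j)$. It is clear if $d \geq r/\tau$. Otherwise $S \cup \{j\}$ has diameter at most $2r/\tau$, and by (\ref{eq:eps}),
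\begin{align*}
w_S \frac{r}{d} \leq C \frac{\epsilon_{|S|}}{rd} = C \tau\, \frac{\tau \sqrt{\epsilon_{|S|+1}}}{r}\, \frac{\sqrt{\epsilon_2}}{d} \leq C \tau \sqrt{w_{S \cup \{j\}}\, w_{\{i,j\}}} \leq C \tau w.
\end{align*}

We have $X_F = \sum w_S Y_S$, where $Y_S$ is the Hamiltonian vector field of $-I_S/2$. Its $i$-th component vanishes for $i \notin S$. For $i \in S$ it equals $V_S(z_i)$, where $V_S$ is the Hamiltonian vector field on $\Sigma$ of the function
\begin{align*}
x \mapsto -\frac{1}{2\Gamma_S} \sum_{l \in S} \Gamma_l\, e(x, z_l).
\end{align*}
The Hessian of $e(\cdot, z_l)$ at its minimum $z_l$ is twice the metric. Therefore, for $i, j \in S$ lying in one chart,
\begin{align*}
|V_S(z_i)| \leq C \diam S, \qquad V_S(z_i) - V_S(z_j) = \big( \ii + O(\diam S) \big) (z_i - z_j).
\end{align*}
Summing over $S$ and using (\ref{eq:hierarchy}), we obtain the bound on $|X_F|$ and (\ref{eq:relative}).

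By (\ref{eq:arg}) and (\ref{eq:relative}), the contribution of a close pair to $\alpha(X_F)$ is
\begin{align*}
\frac{\Gamma_i \Gamma_j}{2\pi} \sum_{S \ni i,j} w_S + O\big( \tau(w+1) \big).
\end{align*}
The same formula holds for a pair at a definite distance, since then $dG_\varepsilon$ is bounded and $w_S \leq C\tau$ for all $S \ni i,j$. Every $S$ contains a pair, so the last assertion follows. \qed

\subsection{Proof of Proposition \ref{prop:orbits}}\label{sub:orbits}

We drop the index $\nu$. By Lemma \ref{lem:relative} the length of $x$ is $O(\tau)$. For close pairs, the real part of $\frac{d}{dt} \log (x_i - x_j)$ is $O(\tau(w+1))$ by (\ref{eq:relative}). So each $e(x_i, x_j)$, and hence each $w_S$, varies along $x$ by a factor $1 + O(\tau)$. In particular the $w_S$ are bounded. After passing to a subsequence,
\begin{align*}
x_i(t) \to p_i \in \Sigma, \qquad w_S(x(t)) \to 2\pi k_S
\end{align*}
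uniformly in $t$, for certain real numbers $k_S \geq 0$.

Let ${\mc S} = \{S : k_S > 0\}$. By (\ref{eq:hierarchy}), each $S \in {\mc S}$ has diameter $O(\tau)$ and is $O(\tau)$-isolated. So ${\mc S}$ is nested. Choose disjoint charts around the distinct points among the $p_i$. If $p_i = p_j$, integration of (\ref{eq:relative}) gives
\begin{align}\label{eq:limit}
x_i(t) - x_j(t) = \exp \Big( 2\pi \ii t \sum_{S \ni i,j} k_S \Big) \big( x_i(0) - x_j(0) \big) \big( 1 + o(1) \big).
\end{align}
Since $x$ is $1$-periodic, the sum in the exponent is an integer. Taking $i$ and $j$ in different children of $S \in {\mc S}$, we see that $\sum_{S' \supset S} k_{S'}$ is an integer. By descending induction every $k_S$ is an integer.

In our charts let $y(t) = \exp(2\pi \ii t \sum k_S P_S)\, x(0)$. By Lemma \ref{lem:model}, $y$ represents the multitwist $({\mc S}, k)$ and also satisfies (\ref{eq:limit}). Hence the linear homotopy from $x$ to $y$ has no collision within a chart. It moves each vortex by $o(1)$, so vortices in different charts do not collide either. Thus $x$ has type $({\mc S}, k)$. \qed

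\appendix

\section{Facts about Floer's equation}\label{sec:appendix}

Let $(M, \omega)$ be a closed symplectic manifold with $\pi_2(M) = 0$, and let $L$ be a closed Lagrangian submanifold. We use the following standard results (see \cite{MS, Salamon, FHS, PSS}).

\begin{enumerate}
\item[({\bf F1})] Consider a sequence of solutions of Floer's equation with bounded energy, with boundary (if any) on $L$, and with data converging in $C^\infty_{loc}$. Either a subsequence converges in $C^\infty_{loc}$, or suitable rescalings converge locally to a nonconstant holomorphic sphere, or to a nonconstant holomorphic disc with boundary on $L$.

\item[({\bf F2})] A finite energy solution on a cylindrical end with $s$-independent data converges to a periodic orbit along a sequence of values of $s$. If this orbit is nondegenerate, the solution converges to it exponentially. Cylinders between nondegenerate orbits are regular for generic $J_t$, and it suffices to vary $J_t$ on an open set containing the orbits.

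\item[({\bf F3})] Suppose that the moduli spaces under consideration are regular, with any constraints at marked points imposed transversally, and that they are compact up to breaking at nondegenerate orbits and Morse critical points. Then the zero-dimensional spaces are finite, and the ends of the one-dimensional spaces correspond bijectively to the once-broken rigid configurations. This includes the ends at which the length of a neck tends to infinity. Counting modulo $2$ therefore gives differentials, chain maps and chain homotopies.
\end{enumerate}

We also need transversality for jets. The argument is the usual one (compare \cite[Section 6]{CM}).

\begin{lemma}\label{lem:trans}
Consider solutions on a connected domain which are holomorphic, for an integrable complex structure, near a marked point $\zeta = 0$. Suppose that for each solution $u$, the Hamiltonian may be varied freely near the graph of $u$ over some nonempty open set $O$. Then for generic Hamiltonians the space of solutions is regular, and the map which takes a jet of fixed order at $0$ is transverse to a given submanifold.
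\end{lemma}

\begin{proof}
Near $0$ the linearized operator $D_u$ is the standard $\overline\partial$ in holomorphic charts. So for every $n \geq 0$, its restriction to sections divisible by $\zeta^n$ is again a real Cauchy--Riemann operator, on a twisted bundle. An element of its cokernel which annihilates all variations of the Hamiltonian vanishes on $O$. By unique continuation it is zero. Hence the universal linearized operator is surjective, even on sections divisible by $\zeta^n$.

Given a holomorphic $(n-1)$-jet, extend it to a section $\xi_0$ with $D_u \xi_0 = 0$ near $0$. The error $D_u \xi_0$ can be cancelled by a section divisible by $\zeta^n$ together with a variation of the Hamiltonian. So the universal moduli space is a Banach manifold on which the jet map is a submersion. The Sard--Smale theorem completes the proof.
\end{proof}

\end{document}
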